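\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defini}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sn}{\mathsf n}
\newcommand{\st}{\mathsf t}
\newcommand{\sm}{\mathsf m}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE\bf On Unitary Representations of Infinite Dimensional Symplectic Group and Other Classical Groups}
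\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
We study arbitrary unitary representations of the universal covering of $Sp(\infty)$. On every finite dimensional symplectic subgroup, a factor representation is shown to be a multiple either of a fixed tensor product of metaplectic representations and their conjugates, or of the regular representation with a fixed central character. This classifies all factor representations up to local unitary equivalence and determines the primitive ideal space with its topology. Representations of the first kind correspond bijectively to $O(p,q)$-covariant representations of a CCR algebra. The results are proved for all ten series of classical groups of infinite real rank.

\section{Introduction}

Our subject is the whole class of unitary representations of the group $Sp(\infty)=\bigcup_n Sp(2n,\R)$. Nothing is required of a representation except strong continuity on each $Sp(2n,\R)$. To include projective representations we work with the universal covering $G=\bigcup_nG_n$, a central extension of $Sp(\infty)$ by $Z\cong\Z$.

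Matsui and Shimada \cite{MS} attached a representation of the double covering to each quasifree state of the CCR algebra, and studied when two of them are quasi-equivalent. Factors not of type I already occur in their family, so no list of all irreducible representations can be expected. The same difficulty is present for $U(\infty)$. There Str\u{a}til\u{a} and Voiculescu \cite{SV} found the right substitute: using an AF algebra, they determined the primitive ideal space, that is, the weak equivalence classes of irreducible representations. It is stressed in \cite{MS} that $Sp(2n,\R)$ is not compact, and that there is no immediate reduction to a gauge invariant algebra. Two questions thus arise. What is the primitive ideal space of $Sp(\infty)$? Which representations come from the CCR algebra?

For non compact inductive limits, the classification theorems known to us concern special classes. Olshanski \cite{Ol} constructed admissible representations by Howe duality. Pickrell \cite{Pi} treated spherical representations, and Nessonov \cite{Ns} admissible representations of the complex groups. Representations with a positivity condition on the energy were classified in \cite{BNRT} and \cite{Nb}. The algebraic counterpart of the first question, on ideals of the enveloping algebra, is studied in \cite{PP}; it does not involve real forms or unitarity.

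The main result is Theorem \ref{main}, in which no such condition is imposed. For $Sp(\infty)$ it reads as follows. Let $\omega_n$ be the metaplectic representation of $G_n$. \emph{For each factor representation $\pi$ of $G$ exactly one of the following holds.}
\begin{enumerate}
\item[(a)] \emph{There is a unique pair of integers $p,q\ge0$ such that $\pi|G_n$ is a multiple of $\omega_n^{\otimes p}\otimes\overline{\omega}_n^{\otimes q}$ for all $n$.}
\item[(b)] \emph{There is a unique character $\chi$ of $Z$ such that $\pi|G_n$ is a multiple of the regular representation $\Ind_Z^{G_n}\chi$ for all $n$.}
\end{enumerate}
Every pair and every character occurs for some irreducible $\pi$. The primitive ideal space is therefore the union of the lattice quadrant $\{(p,q)\}$ and a circle, and Theorem \ref{fell} gives its topology. Theorem \ref{recon} answers the second question: the representations in (a) correspond bijectively to the $O(p,q)$-covariant representations of the CCR algebra of $p+q$ fields. The proofs apply equally to the other classical groups of infinite real rank, and we give them in that generality.

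We use the notion of rank introduced by Howe \cite{Ho} and developed by Li \cite{Li} and Scaramuzzi \cite{Sc}. It is read off from the spectral measure of an abelian unipotent subgroup. The idea of splitting off a metaplectic factor with a Heisenberg subgroup comes from these papers. Sections 4 and 5 and Lemma \ref{dual} adapt their methods to the limit group.

The new point is the case of infinite rank. For $Sp(\infty)$ the spectral variable is an infinite symmetric matrix. One would expect further families in which this matrix has infinitely many positive squares and only finitely many negative ones, such as limits of holomorphic discrete series. We prove that the uncertainty principle forbids all of them. Once both signs occur infinitely often, the metaplectic factors multiply to the regular representation, which absorbs everything else.

The paper is arranged as follows. Sections 2 and 3 introduce the groups and their metaplectic representations. The rank is defined in Section 4. Representations of finite and infinite rank are analysed in Sections 5 and 6. The classification is carried out in Section 7. In the last section we recover the CCR algebra and its gauge group from a representation of finite rank.

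\section{Infinite Dimensional Classical Groups}

Let $\A$ be a real algebra with involution $*$ and let $\epsilon$ be a sign, taken from the table below. In the last row $D=\R,\C$ or $\mathbf H$, and $*$ exchanges the two summands. The first three rows are called the \emph{hermitian cases}. The reader interested only in $Sp(\infty)$ may put $\A=\R$ and $\epsilon=1$ throughout.
\[
\begin{array}{c|c|c|c|c|c}
\A,\ * & \epsilon & \overline G_n & Z & \text{forms} & H\\ \hline
\R,\ \mathrm{id} & + & Sp(2n,\R) & \Z & (p,q) & O(p,q)\\
\C,\ \text{conj.} & + & SU(n,n) & \Z & (p,q) & U(p,q)\\
\mathbf H,\ \text{conj.} & + & SO^*(4n) & \Z & (p,q) & Sp(p,q)\\
\mathbf H,\ \text{conj.} & - & Sp(n,n) & 0 & k & O^*(2k)\\
\C,\ \mathrm{id} & + & Sp(2n,\C) & 0 & k & O(k,\C)\\
\R,\ \mathrm{id} & - & SO_0(n,n) & \Z_2^2 & k\text{ even} & Sp(k,\R)\\
\C,\ \mathrm{id} & - & SO(2n,\C) & \Z_2 & k\text{ even} & Sp(k,\C)\\
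D\oplus D^{\mathrm{op}} & + & SL(2n,D) & \Z_2\text{ or }0 & k & GL(k,D)
\end{array}
\]

For a matrix $c$ over $\A$, let $c^*$ be its transpose with $*$ applied to the entries. Put $\Tr c=\sum_i\re c_{ii}$, where $\re(a,a')=\frac12\re(a+a')$ in the last row. Then $\Tr cc'=\Tr c'c$ and $\Tr c^*=\Tr c$.

The letters $I,J,L$ denote finite subsets of $\mathbf N$, and we write $n$ for $\{1,\dots,n\}$ in subscripts. Let $\Her_I$ be the space of $I\times I$ matrices with $b^*=\epsilon b$. It is its own dual under $(b,s)\mapsto\Tr bs$. We write $b\cong b'$ if $b'=a^*ba$ with $a$ invertible. In the last row, $b$ is determined by its first component, an arbitrary matrix over $D$, and $\rk b$ means the rank of that component.

\begin{defini}
A \emph{form} of size $k\ge0$ is an invertible $\eta\in\Her_k$, considered up to $\cong$. Its \emph{Witt index} $w(\eta)$ is the largest $m$ such that $\eta\cong\theta_m\oplus\eta'$, where
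$\theta_m=\left(\begin{smallmatrix}0&1_m\\ \epsilon1_m&0\end{smallmatrix}\right)$.
\end{defini}

We recall the elementary classification. In the hermitian cases a form is determined by its signature $(p,q)$, and $w=\min(p,q)$. In the other cases it is determined by its size $k$, and $w=[k/2]$. The size must be even in the two orthogonal rows. An integer is called \emph{allowed} if it is the size of a form. Each class of forms is open in $\Her_k$, and each $b\in\Her_I$ satisfies $b\cong\eta\oplus0$ for a unique $\eta$. If $I\cap J=\emptyset$ and the block $b_J$ is invertible, then
\begin{equation}\label{schur}
b_{I\cup J}\cong b_J\oplus(b_I-b_{IJ}b_J^{-1}b_{JI}).
\end{equation}

Let $V$ be the right $\A$-module of finitely supported columns with basis $e_j,f_j$ $(j\in\mathbf N)$, and let $V_I$ be spanned by the $e_j,f_j$ with $j\in I$. Define a matrix $\Omega$ by
\[
e_i^*\Omega f_j=\delta_{ij},\qquad f_i^*\Omega e_j=-\epsilon\delta_{ij},\qquad e_i^*\Omega e_j=f_i^*\Omega f_j=0,
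\]
so that $\Omega^*=-\epsilon\Omega$.

For $n\ge3$ let $\overline G_n$ be the commutator subgroup of the identity component of $\{g\in GL(V_n)\,|\,g^*\Omega g=\Omega\}$. It is the simple Lie group shown in the table. Let $G_n$ be its universal covering. The inclusions $\overline G_n\subset\overline G_{n+1}$ induce isomorphisms of the fundamental group $Z$. Hence $G_n\subset G_{n+1}$, and we put $G=\bigcup_nG_n$.

The Lie algebra $\mathfrak g$ of $G$ contains every nilpotent operator $T\Omega$ with $T^*=\epsilon T$ and $T$ finitely supported. Let $G_I$ be the connected subgroup with Lie algebra $\mathfrak g\cap\mathrm{End}\,V_I$. For $|I|\ge3$ it is a copy of $G_{|I|}$.

\begin{defini}
A \emph{representation} of $G$ is a unitary representation on a separable Hilbert space which is strongly continuous on each $G_n$.
\end{defini}

We need three kinds of elements. Let $e_J$ be the matrix with columns $e_j$, $j\in J$, and define $f_J$ in the same way. Let $I\cap J=\emptyset$, and let $V_I^J$ be the space of matrices with columns in $V_I$ indexed by $J$. Put
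\[
\sn(s)=\exp(e_Lse_L^*\Omega)\quad(s\in\Her_L),\qquad
\st_J(u)=\exp\big((ue_J^*+\epsilon e_Ju^*)\Omega\big)\quad(u\in V_I^J).
\]
The elements $\sn(s)$ form an abelian group $N_L\cong\Her_L$. If $L\cap I=\emptyset$, then $N_L$ commutes with $G_I$ and with all $\st_J(u)$. Computing brackets in $\mathfrak g$, we find
\begin{gather}
\st_J(u)\st_J(v)=\sn\big(\tfrac\epsilon2(u^*\Omega v-v^*\Omega u)\big)\,\st_J(u+v),\label{heis}\\
g\,\st_J(u)\,g^{-1}=\st_J(gu)\quad(g\in G_I),\label{cov}\\
\st_J(e_Iy)=\sn(s),\quad\text{where } s_{IJ}=y,\ s_{JI}=\epsilon y^*,\ s_I=s_J=0.\label{ty}
\end{gather}

Finally, let $SL_L(\A)$ be the group generated by elementary matrices. For $a\in SL_L(\A)$, the map $e_L\mapsto e_La$, $f_L\mapsto f_La^{*-1}$ is a product of exponentials of nilpotent elements of $\mathfrak g$. Let $\sm(a)\in G$ be any lift of it. Then $\sm(a)\sn(s)\sm(a)^{-1}=\sn(asa^*)$.

\section{CCR Algebra and Metaplectic Representations}

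Fix a form $\eta$ of size $k$. The real vector spaces $V_I^k$ and $V^k$ carry the $G$-invariant symplectic form
\[
\sigma_\eta(u,v)=\epsilon\Tr(\eta\,u^*\Omega v).
\]

\begin{defini}
A \emph{Weyl system} over $V_I^k$ or $V^k$ is a family of unitary operators $W(u)$, strongly continuous on finite dimensional subspaces, such that
\[
W(u)W(v)=e^{\frac i2\sigma_\eta(u,v)}W(u+v).
\]
\end{defini}

A Weyl system is the same as a regular representation of the CCR algebra. The Schr\"odinger system acts irreducibly on $\cF_I^\eta=L^2(\A^{k\times I})$ by
\begin{equation}\label{schr}
W(e_Iy)\phi(x)=e^{i\Tr(\eta xy)}\phi(x),\qquad W(f_Iz)\phi(x)=\phi(x-z^*).
\end{equation}
By the Stone--von Neumann theorem, every Weyl system over $V_I^k$ is a multiple of it.

\begin{lm}\label{weil}
\emph{Let $|I|\ge3$.}
\begin{enumerate}
\item \emph{There is a unique representation $\omega_I^\eta$ of $G_I$ on $\cF_I^\eta$ such that $\omega_I^\eta(g)W(u)\omega_I^\eta(g)^*=W(gu)$. The group $Z$ acts by a character $\chi_\eta$ with $\chi_\eta^2=1$.}
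\item \emph{Up to a scalar, $\omega^\eta_I(\sm(a))$ is the operator $\phi(x)\mapsto\phi(xa)$. Moreover}
\begin{equation}\label{weiln}
\omega_I^\eta(\sn(s))\phi(x)=e^{\frac i2\Tr(x^*\eta x\,s)}\phi(x).
\end{equation}
\item \emph{Let $W$ be a Weyl system over $V_I^k$ on $\cH$, and let $\rho$ be a representation of $G_I$ with $\rho(g)W(u)\rho(g)^*=W(gu)$. Then $\cH=\cF_I^\eta\otimes\cK$, the system $W$ acts on the first factor, and $\rho=\omega_I^\eta\otimes\tau$ for a representation $\tau$ of $G_I$.}
\end{enumerate}
\end{lm}

\begin{proof}
(1) Since $G_I$ is simply connected, its action lifts to the metaplectic double covering of $Sp(V_I^k,\sigma_\eta)$. We pull back the Weil representation \cite{LV}. Two solutions differ by a character, and $G_I$ has only the trivial one.

(2) By \eqref{schr}, the two operators written down implement $\sm(a)$ and $\sn(s)$. So the two sides of \eqref{weiln} differ by a character $e^{\frac i2\Tr b_0s}$. Conjugation by $\sm(a)$ gives $a^*b_0a=b_0$ for all $a\in SL_I(\R)$. As $|I|\ge3$, we get $b_0=0$.

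(3) The operator $(\omega_I^\eta(g)\otimes1)^*\rho(g)$ commutes with $B(\cF_I^\eta)\otimes1$, so it equals $1\otimes\tau(g)$.
\end{proof}

Uniqueness shows that $\omega_I^{\eta\oplus\eta'}=\omega_I^\eta\otimes\omega_I^{\eta'}$, and that $\omega^\eta_{I\cup J}|G_I=\omega_I^\eta\otimes1$ on $\cF^\eta_I\otimes\cF^\eta_J$. For $Sp(\infty)$ we have $\omega_n^{(p,q)}=\omega_n^{\otimes p}\otimes\overline\omega_n^{\otimes q}$, and $\chi_{(p,q)}$ sends a generator of $Z$ to $(-1)^{p+q}$.

Every Weyl system $W$ over $V^k$, for example the Fock system, gives a representation $\Pi_W$ of $G$. For each $n$ we write $\cH=\cF_n^\eta\otimes\cK_n$ and put $\Pi_W|G_n=\omega_n^\eta\otimes1$. The representations of \cite{MS} arise in this way from quasifree systems with $k=1$.

\begin{lm}\label{absorb}
\emph{Let $n\ge3$ and $w(\eta)\ge2n$. For every representation $\tau$ of $G_n$, the representation $\rho=\omega_n^\eta\otimes\tau$ satisfies $\rho\cong\Ind_Z^{G_n}(\rho|Z)$.}
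\end{lm}

\begin{proof}
Write $\eta=\theta_{2n}\oplus\eta'$. For the form $\theta_{2n}$, the space $V_n^{4n}=V_n^{2n}\oplus V_n^{2n}$ is the sum of two invariant Lagrangian subspaces. Using the Schr\"odinger system of this splitting and Lemma \ref{weil}(1), we identify $\omega_n^{\theta_{2n}}$ with the natural representation on $L^2(V_n^{2n})$.

Now $V_n^{2n}$ is the space of $2n\times2n$ matrices over $\A$, and almost all of them are invertible. So $\omega_n^{\theta_{2n}}$ is the restriction of the regular representation of $GL_{2n}(\A)$ to the closed subgroup $\overline G_n$. Since the codimension is positive, this is an infinite multiple of $L^2(G_n/Z)$.

Hence $\rho\cong L^2(G_n/Z)\otimes\rho'$, where $\rho'$ is an infinite multiple of $\omega_n^{\eta'}\otimes\tau$. By Fell's absorption principle $\rho\cong\Ind_Z^{G_n}(\rho'|Z)$, and $\rho|Z\cong\rho'|Z$.
\end{proof}

\section{Spectral Measure and Rank}

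Let $(\pi,\cH)$ be a representation of $G$, and let $\Her$ be the space of all $\mathbf N\times\mathbf N$ matrices with $b^*=\epsilon b$. By the spectral theorem and Kolmogorov's extension theorem, there is a unique projection valued measure $\sP$ on $\Her$ such that
\begin{equation}\label{spec}
\pi(\sn(s))=\int e^{\frac i2\Tr bs}\,d\sP(b).
\end{equation}
We identify bounded Borel functions of $b$ with operators, and ``almost every'' refers to $\sP$. Put $\rk b=\sup_L\rk b_L$. Let $b_{>n}$ be the block of $b$ with both indices larger than $n$.

\begin{lm}\label{generic}
\emph{For almost every $b$, the block $b_J$ is invertible whenever $|J|$ is allowed and $|J|\le\rk b$.}
\end{lm}

\begin{proof}
Fix $J\subset L$ with $|J|$ allowed. Let $\mu$ be a finite measure on $\Her_L$ with the same null sets as the spectral measure of $b_L$. For $a\in GL_L(\A)$, the matrix $a\oplus a^{-1}$ is a product of elementary matrices (Whitehead's lemma). Conjugation by $\pi(\sm(a\oplus a^{-1}))$ shows that $\mu$ is quasi-invariant under $c\mapsto a^*ca$.

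Let $B$ be the set of $c\in\Her_L$ such that $\rk c\ge|J|$ and $c_J$ is singular. If $\rk c\ge|J|$, then $(a^*ca)_J$ is invertible for some $a$. Its real determinant is therefore a non-zero polynomial in $a$. So for every $c$, the set of $a$ with $a^*ca\in B$ has Lebesgue measure zero. By Fubini's theorem there is an $a$ with $\mu\{c\,|\,a^*ca\in B\}=0$. Quasi-invariance gives $\mu(B)=0$. There are only countably many pairs $J\subset L$.
\end{proof}

For a form $\eta$ of size $k$ put
\[
B_\eta=\{b\,|\,\rk b=k,\ b_{\{1,\dots,k\}}\cong\eta\},\qquad B_\infty=\{b\,|\,\rk b=\infty\}.
\]
By Lemma \ref{generic}, these sets form a partition of $\Her$ up to a null set. By the same lemma and \eqref{schur}, almost every $b\in B_\eta$ satisfies $b_J\cong\eta$ for all $J$ with $|J|=k$.

\begin{lm}\label{central}
\emph{The projections $\sP(B_\eta)$ and $\sP(B_\infty)$ lie in the center of $\pi(G)''$.}
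\end{lm}

\begin{proof}
They lie in $\pi(G)''$. Lemma \ref{generic} gives $\rk b=\rk b_{>n}$ almost everywhere. Thus, up to a null set, $B_\eta$ is defined by the conditions $\rk b_{>n}=k$ and $b_{\{n+1,\dots,n+k\}}\cong\eta$. Functions of $b_{>n}$ commute with $\pi(G_n)$, and $n$ is arbitrary. Finally $\sP(B_\infty)=1-\sum_\eta\sP(B_\eta)$.
\end{proof}

\begin{defini}
The representation $\pi$ is \emph{of type $\eta$} if $\sP(B_\eta)=1$, and \emph{of infinite rank} if $\sP(B_\infty)=1$.
\end{defini}

\begin{remark}\label{converse}
Suppose that $\pi|G_n$ is contained in a multiple of $\omega_n^\eta$ for all $n$. Then $\pi$ is of type $\eta$, by \eqref{weiln}. Suppose instead that each $\pi|G_n$ is contained in a representation induced from $Z$. Such an induced representation restricts to a multiple of the regular representation of $N_n$. So the spectral measure of $b_n$ is absolutely continuous, and $\pi$ is of infinite rank.
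\end{remark}

\section{Structure of Representations of Finite Rank}

We first construct Weyl operators inside an arbitrary representation $\pi$. Let $I\cap J=\emptyset$ and $|J|=k$. Let $O\subset\Her_J$ be a Borel set contained in the class of a form $\eta$, and put $\cH_O=\sP(b_J\in O)\cH$.

The group $G_I$ and the elements $\st_J(u)$, $u\in V_I^J$, generate together with $N_J$ a connected Lie group in which $N_J$ is central. We decompose its representation on $\cH_O$ as $\int_O^\oplus\pi_c\,d\mu(c)$, where $\pi_c(\sn(s))=e^{\frac i2\Tr cs}$. For a Borel map $u:O\to V_I^J$ put
\[
\pi[u]=\int_O^\oplus\pi_c\big(\st_J(u(c))\big)\,d\mu(c).
\]
If $u$ takes countably many values $u_i$ on sets $O_i$, then $\pi[u]=\sum_i\pi(\st_J(u_i))\sP(b_J\in O_i)$. Pointwise convergence of maps $u$ implies strong convergence of $\pi[u]$. Two consequences follow.
\begin{itemize}
\item $\pi[u]$ commutes with every function of the entries of $b$ whose indices lie outside $I$.
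\item $\pi[u]$ does not change, apart from restriction to a smaller subspace, if $J$ is enlarged and $u$ is extended by zero columns.
\end{itemize}

Choose a Borel map $a:O\to GL_k(\A)$ with $c=a(c)^*\eta\,a(c)$, and define
\begin{equation}\label{defW}
W(u)=\pi\big[\,c\mapsto u\,a(c)^{*-1}\big]\quad(u\in V_I^k),\qquad
x=\eta^{-1}a(b_J)^{*-1}b_{JI}.
\end{equation}

\begin{lm}\label{fields}
\emph{$W$ is a Weyl system on $\cH_O$ for the form $\eta$, and}
\begin{gather*}
\pi(g)W(u)\pi(g)^*=W(gu)\quad(g\in G_I),\\
W(e_Iy)=e^{i\Tr(\eta xy)},\qquad x^*\eta x=b_{IJ}b_J^{-1}b_{JI}.
\end{gather*}
\end{lm}

\begin{proof}
Taking adjoints under the trace gives $\Tr(c\,v^*\Omega u)=-\Tr(c\,u^*\Omega v)$. So \eqref{heis} yields
\[
\pi_c(\st_J(u))\pi_c(\st_J(v))=e^{\frac i2\epsilon\Tr(c\,u^*\Omega v)}\pi_c(\st_J(u+v)).
\]
The substitution of $ua^{*-1}$ and $va^{*-1}$ replaces $c$ by $a^{*-1}ca^{-1}=\eta$. This is the Weyl relation. Covariance follows from \eqref{cov}.

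By \eqref{ty} and \eqref{spec} we have $\pi(\st_J(e_Iy))=e^{i\Tr(b_{JI}y)}$. Approximating $ya(c)^{*-1}$ by step functions, we obtain the formula for $W(e_Iy)$. Finally $x^*=b_{IJ}a^{-1}\eta^{-1}$, which gives the last identity.
\end{proof}

\begin{lm}\label{factor}
\emph{If $|I|\ge3$, the representation of $G_I$ on $\cH_O$ has the form $\omega_I^\eta\otimes\tau$, and}
\[
1\otimes\tau(\sn(s))=\exp\Big(\tfrac i2\Tr\big((b_I-b_{IJ}b_J^{-1}b_{JI})s\big)\Big)\qquad(s\in\Her_I).
\]
\end{lm}

\begin{proof}
The factorization follows from Lemma \ref{fields} and Lemma \ref{weil}(3). Comparing Lemma \ref{fields} with \eqref{schr}, we see that $x$ is the coordinate of the Schr\"odinger factor. So $\omega_I^\eta(\sn(s))\otimes1=e^{\frac i2\Tr(b_{IJ}b_J^{-1}b_{JI}s)}$ by \eqref{weiln}. Divide \eqref{spec} by this operator.
\end{proof}

\begin{prop}\label{finite}
\emph{If $\pi$ is of type $\eta$, then $\pi|G_n$ is a multiple of $\omega_n^\eta$ for all $n\ge3$. The multiplicity is infinite if $\pi\neq0$ and $\eta$ has positive size.}
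\end{prop}

\begin{proof}
Take $I=\{1,\dots,n\}$ and $J=\{n+1,\dots,n+k\}$, and let $O$ be the class of $\eta$. Then $\cH_O=\cH$. Since $\rk b=k$, \eqref{schur} shows that $b_I-b_{IJ}b_J^{-1}b_{JI}=0$ almost everywhere. By Lemma \ref{factor}, $\tau$ is trivial on $N_I$. As $G_n$ is connected with simple Lie algebra, $\tau$ is trivial. The statement on the multiplicity follows by restriction from $G_{n+1}$.
\end{proof}

\section{Structure of Representations of Infinite Rank}

In this section $\pi$ is of infinite rank. In the hermitian cases, let $p(b)$ and $q(b)$ be the suprema of the numbers of positive and negative squares of the finite blocks $b_L$.

\begin{prop}\label{signs}
\emph{In the hermitian cases, $p(b)=q(b)=\infty$ for almost every $b$.}
\end{prop}

\begin{proof}
We treat $q$; the proof for $p$ is obtained by reversing signs. It is enough to prove, for each $j\ge1$, that
\begin{equation}\label{jump}
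q(b_{>j-1})=q(b_{>j})+1\quad\text{almost everywhere on }\{q(b_{>j})<\infty\}.
\end{equation}
Indeed, on the set $\{q(b)<\infty\}$ this gives $q(b)\ge n$ for every $n$, so that set is null.

\emph{Step 1: an infinite family of Weyl systems.}
Fix $j$, and put $I=\{j\}$ and $J_m=\{j+1,\dots,j+m\}$. By Lemma \ref{generic}, all $b_{J_m}$ are invertible almost everywhere. The Gram--Schmidt process gives unique factorizations
\[
b_{J_m}=a_m^*\,\mathrm{diag}(\delta_1,\dots,\delta_m)\,a_m,\qquad\delta_l=\pm1,
\]
with $a_m$ upper triangular with positive diagonal. The matrix $a_m$ is the upper left corner of $a_{m+1}$, and $q(b_{>j})$ is the number of negative $\delta_l$. There are only countably many sequences $\delta$ which are eventually $+1$. Fix one, and let $\cH_\delta$ be the corresponding spectral subspace.

Apply \eqref{defW} with $J=J_m$, $a=a_m$ and $\eta=\mathrm{diag}(\delta_1,\dots,\delta_m)$. For $v\in\R e_j+\R f_j$, let $W_l(v)=W(u)$, where $u$ has $l$-th column $v$ and all other columns zero. The subspace $\cH_\delta$ is invariant under $W_l(v)$ and $\pi(G_I)$, and we restrict all operators to it.

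Since $a_m^{*-1}$ is lower triangular, neither $W_l(v)$ nor the $l$-th entry $x_l$ of the column $x$ depends on $m\ge l$. By Lemma \ref{fields}, the systems $W_l$ commute with each other, and
\begin{gather}
W_l(v)W_l(v')=e^{i\delta_lv^*\Omega v'}W_l(v')W_l(v),\qquad W_l(te_j)=e^{it\delta_l\re x_l},\label{Wl}\\
b_{jj}-b_{IJ_m}b_{J_m}^{-1}b_{J_mI}=b_{jj}-\sum_{l\le m}\delta_l|x_l|^2.\label{pivot}
\end{gather}

\emph{Step 2: the sequence $x_l$ does not tend to zero.}
Let $\mathcal R$ be the von Neumann algebra on $\cH_\delta$ generated by all $W_l(v)$. Let $Q$ be the spectral projection of the set where $\re x_l\to0$. For every $m$, $Q$ belongs to the algebra generated by the $W_l(te_j)$ with $l>m$. So it commutes with $W_1,\dots,W_m$. Hence $Q$ lies in the center of $\mathcal R$.

Put $g_r=\exp(rf_jf_j^*\Omega)\in G_I$, so that $g_re_j=e_j-rf_j$. Conjugation by $\pi(g_r)$ preserves $\mathcal R$. Thus $Q_r=\pi(g_r)Q\pi(g_r)^*$ is central as well. By dominated convergence and covariance,
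\[
W_l(te_j)Q\to Q,\qquad W_l(e_j-rf_j)Q_r\to Q_r
\]
strongly as $l\to\infty$. On the range of the central projection $QQ_r$, both sequences of unitaries therefore tend to $1$, and so does their group commutator. By \eqref{Wl} this commutator is $e^{-itr}$ for all large $l$. Since $t$ is arbitrary, $QQ_r=0$ for $r\ne0$. But $Q_r\to Q$ strongly as $r\to0$. We conclude that $Q=0$.

\emph{Step 3: conclusion.}
By Step 2, $\sum_l|x_l|^2=\infty$ almost everywhere on $\cH_\delta$. As $\delta_l=1$ eventually, \eqref{pivot} tends to $-\infty$. By \eqref{schur}, the block $b_{I\cup J_m}$ has one more negative square than $b_{J_m}$ for all large $m$. This proves \eqref{jump}.
\end{proof}

\begin{prop}\label{infinite}
\emph{In all cases, $\pi|G_n\cong\Ind_Z^{G_n}(\pi|Z)$ for every $n\ge3$.}
\end{prop}

\begin{proof}
Put $J_m=\{n+1,\dots,n+m\}$. For almost every $b$ there is an $m$ such that $b_{J_m}$ is invertible with Witt index at least $2n$. Outside the hermitian cases, $m=4n$ will do, by Lemma \ref{generic}. In the hermitian cases we use in addition Proposition \ref{signs}, which gives $p(b_{>n})=q(b_{>n})=\infty$.

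Divide $\Her$ according to the least such $m$ and the class $\eta$ of $b_{J_m}$. Each of the countably many parts is defined by a condition $b_{J_m}\in O$. By Lemma \ref{factor}, $G_n$ acts on the corresponding subspace as $\omega_n^\eta\otimes\tau$ with $w(\eta)\ge2n$. Apply Lemma \ref{absorb} to each part and take the direct sum.
\end{proof}

\section{Classification of Factor Representations}

Let $\widehat Z$ be the character group of $Z$, and put
\[
\Lambda=\{\text{forms}\}\sqcup\widehat Z.
\]
For $\ell\in\Lambda$ let $\rho_n^\ell=\omega_n^\eta$ if $\ell=\eta$, and $\rho_n^\ell=\Ind_Z^{G_n}\chi$ if $\ell=\chi$.

We write $\pi\prec\pi'$ if $\pi|G_n$ is weakly contained in $\pi'|G_n$ for every $n$. This is the usual weak containment for the inductive limit topology, because each compact subset of $G$ lies in some $G_n$. We can now state the classification.

\begin{thm}\label{main}
\emph{Let $G$ be the universal covering of any of the ten classical groups of Section 2.}
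\begin{enumerate}
\item \emph{Every representation of $G$ has a unique decomposition $\pi=\pi_\infty\oplus\bigoplus_\eta\pi_\eta$ such that, for all $n\ge3$, $\pi_\eta|G_n$ is a multiple of $\omega_n^\eta$ and $\pi_\infty|G_n\cong\Ind_Z^{G_n}(\pi_\infty|Z)$. The corresponding projections are central.}
\item \emph{For each factor representation $\pi$ there is a unique $\ell\in\Lambda$, called its label, such that $\pi|G_n$ is a multiple of $\rho^\ell_n$ for all $n\ge3$.}
\item \emph{Every $\ell\in\Lambda$ is the label of an irreducible representation $\pi^\ell$.}
\item \emph{For non-trivial factor representations $\pi$ and $\pi'$ the following conditions are equivalent:}
\begin{enumerate}
\item \emph{they have the same label;}
\item \emph{$\pi|G_n$ and $\pi'|G_n$ are unitarily equivalent for every $n$;}
\item \emph{$\pi\prec\pi'$.}
\end{enumerate}
\end{enumerate}
\end{thm}

Thus $\Lambda$ is the set of weak equivalence classes of irreducible representations. In the Fell topology, the closure $\overline\Sigma$ of $\Sigma\subset\Lambda$ consists of those $\ell$ with $\pi^\ell\prec\bigoplus_{\ell'\in\Sigma}\pi^{\ell'}$.

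\begin{thm}\label{fell}
\emph{Let $\Sigma\subset\Lambda$.}
\begin{enumerate}
\item \emph{A form belongs to $\overline\Sigma$ only if it belongs to $\Sigma$.}
\item \emph{A character $\chi$ belongs to $\overline\Sigma$ if and only if either $\chi$ lies in the closure of $\Sigma\cap\widehat Z$ in $\widehat Z$, or $\Sigma$ contains forms $\eta$ with $\chi_\eta=\chi$ and arbitrarily large Witt index.}
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}(1)--(3)]
Existence in (1) follows from Lemma \ref{central} and Propositions \ref{finite} and \ref{infinite}. Uniqueness follows from Remark \ref{converse}. For a factor representation only one summand survives and $Z$ acts by scalars. This gives (2).

For (3), we first find some representation with each label. For a form we take $\Pi_W$, with $W$ the Fock system. For $\chi\in\widehat Z$, note that $\rho^\chi_{n+1}|G_n$ is a multiple of $\rho_n^\chi$. Choose $G_n$-equivariant isometries $\rho_n^\chi\to\rho^\chi_{n+1}$ and form the inductive limit of the Hilbert spaces. The restriction of the resulting representation to $G_n$ is contained in a multiple of $\rho_n^\chi$. So it has infinite rank by Remark \ref{converse}, and $Z$ acts by $\chi$.

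Let $\pi$ be one of these representations. Decompose each $\pi|G_n$ into a direct integral with respect to one maximal abelian subalgebra of $\pi(G)'$. The decompositions agree outside a null set, so the fibers are representations of $G$. A countable subgroup generates $\pi(G)''$, and hence almost all fibers are irreducible. The measure $\sP$ and the restriction $\pi|Z$ decompose in the same way. Thus almost every fiber has the required label.
\end{proof}

To separate forms of different sizes we need one estimate. Call a representation of a locally compact group \emph{tempered} if it is weakly contained in the regular representation.

Fix $k\ge0$. Put $d=\dim_\R\A$, $r=dk+2$ and $I=\{1,\dots,r\}$. Let $S$ be the connected subgroup of $G$ which lies over the real matrices $SL_I(\R)$, embedded by $\sm$. The map $\pi_1(SL_r(\R))\to Z$ factors through $\pi_1(SL_{r+1}(\R))=\Z_2$. So $S$ covers $SL_r(\R)$ at most twice.

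\begin{lm}\label{tempered}
\emph{The restriction $\pi^\ell|S$ is tempered if $\ell\in\widehat Z$ or if $\ell$ is a form of size larger than $k$. It is not tempered if $\ell$ is a form of size $k$.}
\end{lm}

\begin{proof}
Since $Z$ is amenable, $\rho_n^\chi$ is tempered, and so is its restriction to $S$.

Let $\ell$ be a form of size $k'$. By Lemma \ref{weil}(2), and because $S$ has no non-trivial characters, $\pi^\ell|S$ is a multiple of the natural representation on $L^2(\R^{dk'\times r})$. If $k'>k$, this has $L^2(\R^{(r-1)\times r})$ as a tensor factor. The group $S$ is transitive on the $(r-1)\times r$ matrices of full rank, with amenable stabilizer. So this factor is tempered, and hence so is the tensor product.

Let $k'=k$. The standard Gaussian is a unit vector fixed by the maximal compact subgroup. Its matrix coefficient at $a_t=\mathrm{diag}(e^t,1,\dots,1,e^{-t})$ is $(\cosh t)^{-(r-2)}$. In a tempered representation, such a coefficient is bounded by the Harish-Chandra function $\Xi$ \cite{CHH}. Harish-Chandra's estimate gives $\Xi(a_t)\le C(1+t)^Me^{-(r-1)t}$ for $t\ge0$, with constants $C,M$. These bounds are incompatible for large $t$.
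\end{proof}

\begin{proof}[Proof of Theorem \ref{fell}]
Weak containment is preserved by restriction to closed subgroups. For a locally compact group, it means the reverse inclusion of kernels in the group $C^*$-algebra.

(1) Let $\eta$ have size $k$. Take $I$ and $S$ as above, and $J$ disjoint from $I$ with $|J|=k$. By Lemma \ref{tempered}, there is $\alpha\in C^*(S)$ which vanishes in the regular representation but not on $\cF_I^\eta$. Let $\varphi\in C_c(\Her_J)\subset C^*(N_J)$ be non-zero and supported in the class of $\eta$. On $\cF_I^\eta\otimes\cF_J^\eta$, the element $\alpha\otimes\varphi$ of $C^*(S\times N_J)$ is a tensor product of two non-zero operators. So it does not vanish in $\pi^\eta$.

It vanishes in $\pi^\ell$ for every $\ell\neq\eta$. If $\ell$ is a character or a form of size larger than $k$, then $\alpha$ vanishes, by Lemma \ref{tempered}. If $\ell=\eta'\not\cong\eta$ has size at most $k$, then $x^*\eta'x\cong\eta$ is impossible. So $\varphi$ vanishes, by \eqref{weiln}.

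(2) The first condition is sufficient by the continuity of induction. The second is sufficient because, by Lemma \ref{absorb}, $\omega_n^\eta$ is a multiple of $\rho_n^{\chi_\eta}$ when $w(\eta)\ge2n$.

Suppose that both conditions fail. Choose $m\ge1$ larger than the Witt indices of all $\eta\in\Sigma$ with $\chi_\eta=\chi$. Choose $\psi\in C(\widehat Z)=C^*(Z)$ with $\psi(\chi)=1$, vanishing on $\Sigma\cap\widehat Z$ and on the finitely many characters $\chi'\ne\chi$ with $\chi'^2=1$. Let $|J|=2m$, and let $\varphi\in C_c(\Her_J)$ be non-zero and supported in the class of $\theta_m$.

If $x^*\eta x\cong\theta_m$ for some $x$, then $w(\eta)\ge m$. So $\psi\otimes\varphi\in C^*(Z\times N_J)$ vanishes in $\pi^\ell$ for all $\ell\in\Sigma$. It does not vanish in $\pi^\chi$, whose restriction to $N_J$ is a multiple of the regular representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
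For non-trivial factor representations, the multiplicity of $\rho_n^\ell$ is countably infinite by Propositions \ref{finite} and \ref{infinite}. So (a) implies (b). Clearly (b) implies (c). By Theorem \ref{fell}, every point of $\Lambda$ is closed, so (c) implies (a).
\end{proof}

For $Sp(\infty)$ the picture is the following. The circle $\widehat Z$ has its usual topology, and the points $(p,q)$ are isolated. A sequence of such points with $\min(p,q)\to\infty$ and $p+q$ of fixed parity converges to $(-1)^{p+q}\in\widehat Z$. Every central character occurs, although only $\pm1$ occur in finite rank. On the double covering $Mp(\infty)$, a single representation locally generates all the others.

\begin{cor}
\emph{Let $F$ be the Fock representation of $Mp(\infty)$. Every continuous positive definite function on $Mp(\infty)$ coincides on each $Mp(2n,\R)$ with a diagonal matrix coefficient of $\bigoplus_{p,q\ge0}F^{\otimes p}\otimes\overline F^{\otimes q}$.}
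\end{cor}

\begin{proof}
Apply Theorem \ref{main}(1) to the GNS representation, whose trivial part has dimension at most one. The part $\pi_\infty$ splits according to the two characters of $Z/2Z$. By Lemma \ref{absorb}, the restrictions of the two pieces to $G_n$ are contained in multiples of $\omega_n^{(2n,2n)}$ and $\omega_n^{(2n+1,2n)}$. For $(p,q)\ne(0,0)$, the restriction of $F^{\otimes p}\otimes\overline F^{\otimes q}$ is an infinite multiple of $\omega_n^{(p,q)}$.
\end{proof}

\section{Covariant Representations of CCR Algebra}

Fix a form $\eta$ of size $k\ge1$, and omit it from the notation. Its \emph{gauge group} is
\[
H=\{h\in GL_k(\A)\,|\,h^*\eta h=\eta\},
\]
the unimodular group in the last column of the table. It acts on $V^k$ by $u\mapsto uh^*$. This action preserves $\sigma_\eta$ and commutes with $G$.

\begin{defini}
A \emph{covariant system} $(W,U)$ consists of a Weyl system $W$ over $V^k$ and a continuous unitary representation $U$ of $H$ on the same separable space, such that $U(h)W(u)U(h)^*=W(uh^*)$.
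\end{defini}

On $\cF_I$ this relation is satisfied by $U_I(h)\phi(x)=\phi(h^{-1}x)$. For $|I|=k$, the representation $U_I$ is the restriction of the regular representation of $GL_k(\A)$. So it is an infinite multiple of the regular representation of $H$.

Any Weyl system $W$ on $\cK$ \emph{induces} a covariant system on $L^2(H,\cK)$:
\[
(\widetilde W(u)\xi)(t)=W(ut^{*-1})\xi(t),\qquad(\mathsf L(h)\xi)(t)=\xi(h^{-1}t).
\]

Put $\mathcal A_n=U_n(H)'\subset B(\cF_n)$. The next lemma is the von Neumann algebra form of Howe duality in the stable range. We include its short proof.

\begin{lm}\label{dual}
\emph{If $n>k$ and $n\ge3$, then $\omega_n^\eta(G_n)''=\mathcal A_n$.}
\end{lm}

\begin{proof}
By the uniqueness in Lemma \ref{weil}(1), $U_n(H)$ commutes with $\omega_n^\eta(G_n)$. Conversely, let $T$ commute with $\omega_n^\eta(G_n)$. Let $X\subset\A^{k\times n}$ be the conull set of matrices having a right inverse.

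The map $x\mapsto x^*\eta x$ separates the $H$-orbits in $X$. Indeed, let $x^*\eta x=x'^*\eta x'$ and $xy=1$. Then $x=hx'$ with $h=\eta^{-1}y^*x'^*\eta$, and $h\in H$ because $x'$ has a right inverse.

By Lemma \ref{weil}(2), $T$ therefore commutes with $L^\infty(H\backslash X)$ and with the right action of $SL_n(\A)$. Since $n>k$, this action is transitive on $X$. By Mackey's imprimitivity theorem, the commutant of this system is isomorphic to the commutant of the stabilizer of one orbit $Hx_0$, acting on $L^2(Hx_0)=L^2(H)$. The stabilizer acts through all right translations of $H$. So the commutant is generated by the left translations, which correspond to $U_n(H)$. Hence $T\in U_n(H)''$.
\end{proof}

\begin{thm}\label{recon}
\emph{On each separable Hilbert space there is a bijection between the representations of $G$ of type $\eta$ and the covariant systems, with the following properties.}
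\begin{enumerate}
\item \emph{Corresponding objects generate the same von Neumann algebra, and corresponding pairs have the same intertwining operators. In particular irreducibility, factor type, unitary equivalence and quasi-equivalence are preserved.}
\item \emph{For every Weyl system $W$, the representation corresponding to $(\widetilde W,\mathsf L)$ is unitarily equivalent to $\Pi_W$.}
\end{enumerate}
\end{thm}

\begin{proof}
Below, $n>k$ and $n\ge3$. We embed $\mathcal A_n$ in $\mathcal A_{n+1}$ by $T\mapsto T\otimes1$. By Proposition \ref{finite}, Remark \ref{converse} and Lemma \ref{dual}, a representation of type $\eta$ is the same as a compatible family of normal unital representations of the algebras $\mathcal A_n$.

Let $\mathcal C_n$ be the von Neumann algebra on $L^2(H)\otimes\cF_n$ generated by the system induced from the Schr\"odinger system. This is the crossed product of $B(\cF_n)$ by $H$. The map $T\mapsto T\otimes1$ embeds $\mathcal C_n$ in $\mathcal C_{n+1}$ and respects the generators.

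The unitary $(\Theta\xi)(t)=U_n(t)\xi(t)$ carries $\widetilde W(u)$ to $1\otimes W(u)$, and $\mathsf L(h)$ to $\mathsf L(h)\otimes U_n(h)$. Hence $\Theta\mathcal C_n\Theta^*=\mathsf L(H)''\otimes B(\cF_n)$. Let $\mathsf R$ be the right regular representation. Taking commutants and conjugating back, we obtain
\begin{equation}\label{comm}
\mathcal C_n=\{\mathsf R(h)\otimes U_n(h)\,|\,h\in H\}'.
\end{equation}

A compatible family of normal unital representations of the $\mathcal C_n$ gives a covariant system. Conversely, let $(W,U)$ be a covariant system. The Stone--von Neumann theorem gives
\[
\cH=\cF_n\otimes\cF_J\otimes\cK,\qquad U=U_n\otimes U_J\otimes U',\qquad J=\{n+1,\dots,n+k\}.
\]
By Fell's absorption principle, $U_J\otimes U'$ is a multiple of $\mathsf L$. So the part of $(W,U)$ over $V_n^k$ is a multiple of the system generating $\Theta\mathcal C_n\Theta^*$. It therefore extends to a normal representation of $\mathcal C_n$.

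It remains to identify the two sequences of algebras. Both $U_k$ and $\mathsf R\otimes U_k$ are countably infinite multiples of the regular representation. Choose a unitary intertwiner $Y:\cF_k\to L^2(H)\otimes\cF_k$. Then $Y\otimes1$ intertwines $U_n$ with $\mathsf R\otimes U_n$. By \eqref{comm}, it carries $\mathcal A_n$ onto $\mathcal C_n$, compatibly with the embeddings. This gives the bijection and (1).

For (2), write $\cK=\cF_n\otimes\cK_n$. On $L^2(H)\otimes\cK$ the algebra $\mathcal C_n$ acts by $T\mapsto T\otimes1$. Hence the unitary $Y\otimes1:\cK\to L^2(H)\otimes\cK$, which does not depend on $n$, gives the required equivalence.
\end{proof}

Two choices of $Y$ differ by a unitary in $\mathcal A_k$. So the resulting bijection between unitary equivalence classes is canonical.

\begin{remark}
For $Sp(\infty)$ and $k=1$ the gauge group is $\{\pm1\}$. The reduction to the $\Z_2$-covariant theory of the CCR algebra thus holds once each finite set of degrees of freedom is completed to a von Neumann algebra. By Theorem \ref{main}, the quasifree representations of \cite{MS} and their even and odd parts are all unitarily equivalent on each $G_n$. The Hilbert--Schmidt condition of that paper measures a difference which is invisible on every finite dimensional subgroup $G_n$.
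\end{remark}

We have not classified the irreducible representations within one label up to unitary equivalence; for a form of positive size, Theorem \ref{recon} converts this into the same problem for covariant representations of the CCR algebra. Groups of finite real rank, such as $SO_0(p,\infty)$, are not covered by our method.

\end{document}
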